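\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\bk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm{m}}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\weyl}{\mathsf{M}}
\newcommand{\coweyl}{\mathsf{N}}
\newcommand{\irr}{\mathsf{L}}
\newcommand{\tilt}{\mathsf{T}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\coH}{\mathsf{H}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\rmZ}{\mathrm{Z}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Wh}{\mathrm{Wh}}
\newcommand{\mix}{\mathrm{mix}}
\newcommand{\tcN}{\widetilde{\mathcal{N}}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bXpp}{\mathbf{X}^{+,\mathrm{reg}}}
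\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\bL}{\mathsf{\Lambda}}
\newcommand{\Rn}{\mathsf{Rn}}
\newcommand{\Waff}{W_{\mathrm{aff}}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\Rep}{\mathsf{Rep}}
\newcommand{\Repf}{\mathsf{Rep}^{\mathrm{f}}}
\newcommand{\Coh}{\mathsf{Coh}}
\newcommand{\Perv}{\mathsf{Perv}}
\newcommand{\Db}{D^{\mathrm{b}}}
\newcommand{\Dfg}{D^{\mathrm{fg}}}
\newcommand{\simto}{\xrightarrow{\sim}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
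\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ch}{ch}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Blocks and Springer resolutions in arbitrary characteristic]{Blocks of reductive groups and parabolic Springer resolutions in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In characteristic larger than the Coxeter number, Achar and Riche described certain blocks of representations of a reductive group by coherent sheaves on parabolic Springer resolutions. In this paper we remove the assumption on the characteristic. We obtain such a description for every block in good characteristic. In bad characteristic we obtain it for all blocks outside an explicit list, for which we show that none exists. As applications, we prove a graded Finkelberg--Mirkovi\'c conjecture for singular blocks below the Coxeter number, and we compute the cohomology ring of the first Frobenius kernel for all very good primes. The latter computation uses a vanishing theorem for cotangent bundles of partial flag varieties, which we prove in all good characteristics.
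\end{abstract}

\maketitle

\section{Introduction}

\subsection{The setting}
\label{ss:setting}

Fix an algebraically closed field $\bk$ of characteristic $\ell>0$ and a connected reductive group $G$ over $\bk$, with Borel subgroup $B$ and maximal torus $T\subset B$. We write $\bX$ for the weight lattice, $\Phi$ for the root system, $W$ for the Weyl group and $S$ for the set of simple reflections. The roots of $B$ are the negative ones. Throughout the paper we assume that
\begin{equation}
\label{eqn:assumption}
\text{$G$ has simply connected derived subgroup, and $\bX/\Z\Phi$ has no $\ell$-torsion.}
\end{equation}
This restricts neither $\ell$ nor $\Phi$. Indeed, a simply connected semisimple group is always the derived subgroup of a group satisfying~\eqref{eqn:assumption}, and each of its blocks is equivalent to a block of the larger group. The second condition is automatic when $\ell$ is very good.

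The group $\Waff=W\ltimes\bX$ acts on $\bX$ by $(wt_\mu)\bullet\lambda=w(\lambda+\ell\mu+\rho)-\rho$. For $\lambda\in\bX$, let $\Rep_\lambda(G)$ be the category of finite-dimensional $G$-modules whose composition factors have highest weights in $\Waff\bullet\lambda$. By the linkage principle, the category $\Repf(G)$ of all finite-dimensional $G$-modules is the direct sum of these subcategories, one for each orbit.

For $I\subset S$, let $P_I\supset B$ be the corresponding parabolic subgroup and $\fn_I$ the Lie algebra of its unipotent radical. A dot indicates a Frobenius twist. We set
\[
\tcN_I=\dot G\times^{\dot P_I}\dot\fn_I,\qquad \bL_I=\textstyle\bigwedge^\bullet\dot\fn_I ,
\]
where $z\in\Gm$ acts on the fibers of $\tcN_I$ by $z^{-2}$, and $\bL_I$ is a dg-algebra with generators in degree $-1$ and zero differential. Inspired by the work of Arkhipov--Bezrukavnikov--Ginzburg on quantum groups~\cite{abg}, Achar and Riche~\cite{ar} studied functors
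\begin{equation}
\label{eqn:players}
\Db\Coh^{\dot G\times\Gm}(\tcN_I)\xrightarrow{\varkappa_I}\Dfg_{\dot P_I}(\bL_I)\xrightarrow{\psi_I}\Db\Repf(P_I)\xrightarrow{R\Ind_{P_I}^G}\Db\Repf(G).
\end{equation}
The second category is the derived category of $\dot P_I$-equivariant dg-modules with finite-dimensional cohomology, and $\varkappa_I$ is a form of Koszul duality. Suppose that $\ell$ exceeds the Coxeter number $h$. Their \emph{formality theorem} then says that $\psi_I$ is fully faithful. Their \emph{induction theorem} says that $R\Ind_{P_I}^G$ identifies the image of $\psi_I$ with $\Db\Rep_\lambda(G)$, for a particular weight $\lambda$ attached to $I$.

Both statements can fail for small $\ell$ (Remark~\ref{rmk:failure}). Our aim is to show that their composition remains true in every characteristic, and to find all the blocks that can be described in this way.

\subsection{Statements}

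Following~\cite{ar}, we call a triangulated functor $F$ on $\Db\Coh^{\dot G\times\Gm}(\tcN_I)$ \emph{degrading} if its image generates its target as a triangulated category, and if there is an isomorphism $F\circ\la1\ra[1]\cong F$ which induces isomorphisms
\[
\bigoplus_{n\in\Z}\Hom(\cF,\cG\la n\ra[n])\simto\Hom(F(\cF),F(\cG)).
\]
Here $\la1\ra$ is the twist by the tautological character of $\Gm$.

For $\lambda\in\bX$, set $\Phi_\lambda=\{\alpha\in\Phi\mid\la\lambda+\rho,\alpha^\vee\ra\in\ell\Z\}$. Let $\Phi_I$ be the root subsystem generated by the simple roots $\alpha_s$ with $s\in I$. We say that $\lambda$ is \emph{$I$-adapted} if
\[
\Phi_\lambda=\Phi_I\qquad\text{and}\qquad\la\lambda+\rho,\alpha^\vee\ra=0\quad\text{for all }\alpha\in\Phi_I .
\]
The weights considered in~\cite{ar} have this property.

\begin{thm}
\label{thm:main}
Let $\ell$ be any prime, and let $\lambda$ be an $I$-adapted weight. There is an equivalence of triangulated categories
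\[
\Omega_\lambda:\Dfg_{\dot P_I}(\bL_I)\simto\Db\Rep_\lambda(G).
\]
The composition $F_\lambda=\Omega_\lambda\circ\varkappa_I:\Db\Coh^{\dot G\times\Gm}(\tcN_I)\to\Db\Rep_\lambda(G)$ is a degrading functor, and for $V\in\Repf(\dot G)$ there is a natural isomorphism
\begin{equation}
\label{eqn:linear}
F_\lambda(\cF\otimes V)\cong F_\lambda(\cF)\otimes\Fr^*(V).
\end{equation}
\end{thm}

The next statement shows that the range of Theorem~\ref{thm:main} cannot be enlarged.

\begin{thm}
\label{thm:range}
Assume that $\Phi$ is irreducible, with simple roots $\alpha_1,\dots,\alpha_r$ and highest coroot $\sum m_i\alpha_i^\vee$. For $\lambda\in\bX$, the following conditions are equivalent.
\begin{enumerate}
\item\label{it:r1} The orbit $\Waff\bullet\lambda$ contains an $I$-adapted weight for some $I\subset S$.
\item\label{it:r2} For some $J\subset S$, there is a degrading functor from $\Db\Coh^{\dot G\times\Gm}(\tcN_J)$ to $\Db\Rep_\lambda(G)$ which satisfies~\eqref{eqn:linear}.
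\item\label{it:r3} There is no pair $(\lambda',i)$ with $\lambda'\in\Waff\bullet\lambda$, $m_i=\ell$, and $\la\lambda'+\rho,\alpha_j^\vee\ra=\delta_{ij}$ for all $j$.
\end{enumerate}
\end{thm}

Condition~\eqref{it:r1} can be checked on each irreducible component of $\Phi$. Hence Theorem~\ref{thm:main} describes \emph{all} of $\Db\Repf(G)$ whenever $\ell$ is good. This includes every root system when $\ell\geq7$, and $\mathrm{GL}_n$ for every $\ell$.

\subsection{Baby Verma modules and the strategy of proof}

The proof in~\cite{ar} rests on wall-crossing functors in a regular block, and for $\ell<h$ no such block exists. We keep the functor of~\cite{ar}, but we study it through its left adjoint, which is a Steinberg component of $\fn_I$-homology. Full faithfulness then becomes a statement about the homology of a family of baby Verma modules parametrized by $\dot G/\dot P_I$.

To prove this statement we let the $\ell$-character of these modules vary. By a dimension count, the homology of the larger family is a Cohen--Macaulay module. Its support can therefore be found by looking at regular semisimple $\ell$-characters, where the computation is elementary. This use of commutative algebra is in the spirit of Bridgeland--King--Reid~\cite{bkr}. It requires no knowledge of the center of the enveloping algebra, which is why bad primes cause no difficulty.

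\subsection{The graded Finkelberg--Mirkovi\'c conjecture}

Suppose that $\bk=\overline{\mathbb{F}}_\ell$ and that $\ell$ is very good. Let $\Gr$ be the affine Grassmannian of the Langlands dual group of $\dot G$. Achar--Cooney--Riche~\cite{acr} study a category $\Perv^\mix_{\Wh,I}(\Gr,\bk)$ of mixed perverse sheaves satisfying a Whittaker condition along $I$. Its simple objects are labeled, up to Tate twist, by
\[
\bXpp_I=\{\mu\in\bX\mid\la\mu,\alpha_s^\vee\ra>0\text{ for all }s\in I\}.
\]
Let $w_\mu$ be the shortest element of $Wt_\mu$. The following result was known for $\ell>h$, by~\cite{ar} when $I=\varnothing$ and by~\cite{acr} in general.

\begin{thm}
\label{thm:fm}
Let $\ell$ be very good. Let $\lambda\in\bX$ satisfy $0\leq\la\lambda+\rho,\alpha^\vee\ra<\ell$ for all positive roots $\alpha$, and set $I=\{s\in S\mid s\bullet\lambda=\lambda\}$. There is an exact functor
\[
\bQ_\lambda:\Perv^\mix_{\Wh,I}(\Gr,\bk)\to\Rep_\lambda(G)
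\]
which takes the standard, costandard, simple and indecomposable tilting objects labeled by $\mu$ to the corresponding modules of highest weight $w_\mu\bullet\lambda$. Moreover, there is an isomorphism $\bQ_\lambda\circ\la1\ra\cong\bQ_\lambda$ which induces, for all $k$, isomorphisms
\[
\bigoplus_{n\in\Z}\Ext^k(\cF,\cG\la n\ra)\simto\Ext^k_G(\bQ_\lambda(\cF),\bQ_\lambda(\cG)).
\]
\end{thm}

In type $A$, every $\Waff$-orbit contains such a weight. In contrast with Theorem~\ref{thm:main}, a description by perverse sheaves does require an assumption on $\ell$: in \S\ref{ss:counterexample} we show that it fails for the principal block of $\mathrm{GSp}_4$ in characteristic $2$.

\subsection{Application: cohomology of the Frobenius kernel}

Let $G_1$ be the Frobenius kernel of $G$. For $\ell>h$, Friedlander--Parshall~\cite{fp} and Andersen--Jantzen~\cite{aj} identified $\coH^\bullet(G_1,\bk)$ with the ring of functions on the nilpotent cone.

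\begin{thm}
\label{thm:cohomology}
Assume that $\ell$ is good, and choose $I\subset S$ such that $\Phi_I$ is $W$-conjugate to $\Phi_0=\{\alpha\in\Phi\mid\la\rho,\alpha^\vee\ra\in\ell\Z\}$. Then $\coH^{\mathrm{odd}}(G_1,\bk)=0$, and there is a $\dot G$-equivariant isomorphism of graded algebras
\[
\coH^{2\bullet}(G_1,\bk)\cong\Ind_{\dot P_I}^{\dot G}\Sym^\bullet(\dot\fn_I^*)=\cO(\tcN_I).
\]
For $G=\mathrm{GL}_n$ and any $\ell$, this is the ring of functions on the reduced variety $\{x\in\dot\fg\mid x^\ell=0\}$.
\end{thm}

This answer was predicted by Bendel--Nakano--Parshall--Pillen~\cite{bnpp}. They obtained it when $\ell$ is roughly larger than $h/2$, and for odd very good $\ell$ they reduced it to a vanishing statement; see~\cite[\S2.4]{bendel}. Theorem~\ref{thm:main} gives a uniform proof of such a reduction. We prove the vanishing statement for all parabolic subgroups.

\begin{thm}
\label{thm:vanishing}
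If $\ell$ is good, then $\coH^i(\tcN_I,\cO_{\tcN_I})=0$ for all $I\subset S$ and $i>0$.
\end{thm}

Previously known cases include $I=\varnothing$, due to Kumar--Lauritzen--Thomsen~\cite{klt}, and type $A$~\cite{mvdk,tange}. Our proof starts from the Frobenius splitting constructed in~\cite{klt}.

\subsection{Relationship with other work}

The counterpart of Theorem~\ref{thm:main} for Lie algebras is the singular localization theorem of Bezrukavnikov--Mirkovi\'c--Rumynin~\cite{bmr}, together with Riche's version for restricted modules~\cite{riche}. These works impose restrictions on $\ell$, and we do not use them, but our notion of an adapted weight is modeled on the singularity condition of~\cite{bmr}. Taking Steinberg components of Lie algebra (co)homology is an idea found in~\cite{bnpp} as well as in~\cite{ar}. Riche--Williamson~\cite{rw} describe the tilting modules of every block, for every $\ell$, by parity sheaves; their method does not involve coherent sheaves.

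Bezrukavnikov--Riche~\cite{br} have proved the original, ungraded, Finkelberg--Mirkovi\'c conjecture for the principal block, under assumptions close to $\ell>h$. We do not prove an ungraded version for smaller $\ell$. Outside type $A$ there are also blocks which are covered by Theorem~\ref{thm:main} but not by Theorem~\ref{thm:fm}; these would require Whittaker conditions along affine simple roots.

\subsection{Contents}

Part~\ref{pt:prelim} contains the construction of the functors and the study of baby Verma modules. Theorems~\ref{thm:main} and~\ref{thm:range} are proved in Part~\ref{pt:equiv}, and the remaining theorems in Part~\ref{pt:appl}.

\part{Preliminaries}
\label{pt:prelim}

\textbf{Overview.} In Section~\ref{sec:functors} we define $\Omega_\lambda$ and compute its left adjoint. Section~\ref{sec:verma} contains the vanishing result on which the proof of Theorem~\ref{thm:main} depends.

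\section{The functor \texorpdfstring{$\Omega_\lambda$}{Omega} and its adjoint}
\label{sec:functors}

\subsection{Notation and weights}

For an affine group scheme $H$, we write $\Rep(H)$ for the category of all algebraic $H$-modules, and $E_H$ for the coinvariants of a module $E$. The Frobenius kernel of $H$ is denoted by $H_1$. The Chevalley--Eilenberg complex of a Lie algebra $\mathfrak{a}$ with coefficients in $E$ is denoted by $\sC(\mathfrak{a},E)$. It has $\bigwedge^i\mathfrak{a}\otimes E$ in degree $-i$, and computes $\coH_\bullet(\mathfrak{a},E)$.

Let $\bX^+$ be the set of dominant weights. For $\eta\in\bX^+$, the Weyl, induced, simple and indecomposable tilting modules of highest weight $\eta$ are $\weyl(\eta)$, $\coweyl(\eta)$, $\irr(\eta)$ and $\tilt(\eta)$. We write $W_I$ and $W_\lambda$ for the Weyl groups of $\Phi_I$ and $\Phi_\lambda$. For each $I$ we choose $\varsigma_I\in\bX$ with $\la\varsigma_I,\alpha_s^\vee\ra=1$ for $s\in I$, and $\la\varsigma_I,\alpha_s^\vee\ra=0$ for $s\notin I$.

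\begin{lem}
\label{lem:weights}
Let $\lambda\in\bX$.
\begin{enumerate}
\item\label{it:stab} For $w\in W$, we have $w\bullet\lambda\in\lambda+\ell\bX$ if and only if $w\in W_\lambda$.
\item\label{it:bij} Suppose that $\lambda$ is $I$-adapted. For $\mu\in\bXpp_I$, the orbit $W\bullet(\lambda+\ell\mu)$ contains a dominant weight $\eta(\mu)$. The map $\mu\mapsto\eta(\mu)$ is a bijection from $\bXpp_I$ to $\bX^+\cap\Waff\bullet\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
\eqref{it:stab} By~\eqref{eqn:assumption} we have $\Z\Phi\cap\ell\bX=\ell\Z\Phi$. So the condition says that $w$ is the image of an element of $W\ltimes\Z\Phi$ fixing $\lambda$. The stabilizer of $\lambda$ in this group is generated by reflections, so its image is $W_\lambda$.

\eqref{it:bij} The integer $\la\lambda+\ell\mu+\rho,\alpha^\vee\ra$ is prime to $\ell$ if $\alpha\notin\Phi_I$, and equals $\ell\la\mu,\alpha^\vee\ra$ if $\alpha\in\Phi_I$. Thus $\lambda+\ell\mu+\rho$ is regular exactly when $\mu\in W_I\bXpp_I$. By~\eqref{it:stab}, the weights $\lambda+\ell\mu$ and $\lambda+\ell\mu'$ are dot-conjugate under $W$ exactly when $\mu'\in W_I\mu$. The claim follows.
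\end{proof}

\subsection{Steinberg modules}

In the rest of this section, and in Section~\ref{sec:proof}, we fix $I$ and an $I$-adapted weight $\lambda$. We write $P=M\ltimes N$ for the Levi decomposition of $P_I$ with $T\subset M$, and set $\fn=\fn_I$, $\bL=\bL_I$ and $d=\dim\fn$. Let
\[
\St_\lambda=\Ind_B^P(\lambda+\ell\varsigma_I).
\]
The weight $\lambda+\ell\varsigma_I$ takes the value $\ell-1$ on the simple coroots of $M$. Hence $\St_\lambda$ is a Steinberg module for $M$. In particular it is simple, projective and injective over $M_1$~\cite[II.3.18, II.10.2]{jantzen}.

The Steinberg module $\St=\coweyl((\ell-1)\varsigma_S)$ of $G$ is projective over $G_1$, and hence over $P_1$ and $N_1$. So the $P$-module $\St^{N_1}$ has dimension $\ell^{|\Phi_I^+|}$. It contains the lowest weight vector of $\St$, whose weight takes the value $1-\ell$ on every simple coroot. Comparing dimensions, we see that it too is a Steinberg module for $M$. Twisting $\St$ by a character of $P$, we obtain a $P$-module $\rmZ$ such that
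\begin{equation}
\label{eqn:Z}
\text{$\rmZ$ is projective and injective over $P_1$, and $\rmZ^{N_1}\cong\St_\lambda$.}
\end{equation}

\subsection{Construction of the functor}

The following construction is that of~\cite[\S5.1, \S6.1]{ar}, where $\lambda=-\varsigma_I$. Let $\Rn=\bL\otimes\cU(\fn)$, with the differential that sends the generator of $\bL$ attached to $x\in\fn$ to $x^\ell-x^{[\ell]}$. Let $\mathsf{n}$ be the restricted enveloping algebra of $\fn$. There are $P$-equivariant morphisms of dg-algebras
\[
\bL\xleftarrow{\ \sigma\ }\Rn\xrightarrow{\ \pi\ }\mathsf{n},
\]
where $\sigma$ is induced by the augmentation of $\cU(\fn)$. Since $\cU(\fn)$ is free over its Frobenius center, $\pi$ is a quasi-isomorphism. A $P$-equivariant $\mathsf{n}$-module is a module over $H:=N_1\rtimes P$, so $\pi^*$ is an equivalence $D^+\Rep(H)\simto D^+_P(\Rn)$; see~\cite[\S2.6]{ar}. Let $q:H\to G$ be the homomorphism $(n,p)\mapsto np$, and let $R\Ind_H^G$ be the right adjoint of $q^*$. We define
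\[
\Omega_\lambda:D^+_{\dot P}(\bL)\to D^+\Rep(G),\qquad
\Omega_\lambda(X)=R\Ind_H^G\,(\pi^*)^{-1}\sigma^*(\Fr^*(X)\otimes\rmZ).
\]
Each step commutes with tensoring by a $\dot G$-module, the last one by the tensor identity. Hence for $V\in\Repf(\dot G)$ we have isomorphisms
\begin{equation}
\label{eqn:Omega-linear}
\Omega_\lambda(X\otimes V)\cong\Omega_\lambda(X)\otimes\Fr^*(V),
\end{equation}
natural in $X$ and $V$ and compatible with tensor products in $V$.

The category $D^+_{\dot P}(\bL)$ has a standard t-structure. Its heart is $\Rep(\dot P)$, with $\bL$ acting through its augmentation.

\begin{lem}
\label{lem:Omega-V}
For $V\in\Rep(\dot P)$, there is a natural isomorphism
\[
\Omega_\lambda(V)\cong R\Ind_P^G(\St_\lambda\otimes\Fr^*(V)).
\]
\end{lem}

\begin{proof}
We must apply $R\Ind_H^G$ to $\Fr^*(V)\otimes\rmZ$, on which $H$ acts through its second factor. The map $q$ has image $P$ and kernel $K=\{(n,n^{-1})\}\cong N_1$. Derived induction along $q:H\to P$ is the functor of derived $K$-invariants. By~\eqref{eqn:Z}, our module is injective over $K$, with invariants $\Fr^*(V)\otimes\St_\lambda$.
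\end{proof}

\subsection{The left adjoint}

\begin{lem}
\label{lem:adjoint}
The functor $\Omega_\lambda$ has a left adjoint $\Xi_\lambda$, of cohomological amplitude contained in $[-d,0]$. For $E\in\Rep(G)$, the cohomology of $\Xi_\lambda(E)$ is that of the complex $(\St_\lambda^*\otimes\sC(\fn,E))_{M_1}$.
\end{lem}

\begin{proof}
On dg-modules, the functor $X\mapsto\Fr^*(X)\otimes\rmZ$ has the left adjoint $Y\mapsto(\rmZ^*\otimes Y)_{P_1}$. Both are exact, by~\eqref{eqn:Z}, so they remain adjoint on derived categories. Equivariant dg-modules admit equivariant K-flat resolutions~\cite[\S2.6]{ar}, so $\sigma^*$ has the left adjoint $\bL\otimes^L_{\Rn}(-)$. Hence we can take
\[
\Xi_\lambda(E)=\bigl(\rmZ^*\otimes(\bL\otimes^L_{\Rn}\pi^*q^*E)\bigr)_{P_1}.
\]
Now $\Rn$ is a bounded complex of free $\cU(\fn)$-modules, and $\bL=\bk\otimes_{\cU(\fn)}\Rn$. So the complex of $P$-modules underlying $\bL\otimes^L_{\Rn}\pi^*q^*E$ is $\bk\otimes^L_{\cU(\fn)}E\cong\sC(\fn,E)$. This gives the bound on the amplitude.

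If $E$ is a module, $N_1$ acts trivially on $\coH_i(\fn,E)$. Since $(\rmZ^*)_{N_1}\cong\St_\lambda^*$, we obtain
\[
\coH^{-i}(\Xi_\lambda(E))\cong(\St_\lambda^*\otimes\coH_i(\fn,E))_{M_1}.
\]
We conclude using the exactness of $(\St_\lambda^*\otimes-)_{M_1}$.
\end{proof}

\subsection{Koszul duality}
\label{ss:koszul}

For a $\dot P$-module $V$, let $\cL(V)$ be the associated sheaf on $\dot G/\dot P$, and $\cL_{\tcN_I}(V)$ its pullback to $\tcN_I$. We will use three properties of the functor $\varkappa_I$ of~\cite[\S4.2, \S9.8]{ar}, whose construction is valid over any field. It is degrading; it commutes with tensoring by finite-dimensional $\dot G$-modules; and $\varkappa_I(\cL_{\tcN_I}(V))\cong V$ for $V\in\Repf(\dot P)$.

\section{Homology of baby Verma modules}
\label{sec:verma}

\subsection{The acyclicity lemma}

\begin{lem}
\label{lem:acyclicity}
Let $Y$ be a smooth variety, and let $C$ be a complex of vector bundles on $Y$ in degrees $-m,\dots,0$. Suppose that the fibers of $C$ are acyclic outside a closed subset of codimension at least $m$. Then $C$ has cohomology only in degree $0$, and every associated point of $\cH^0(C)$ has codimension $m$.
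\end{lem}

\begin{proof}
The complex is exact near any point where its fiber is acyclic. The first claim is then the acyclicity lemma of Peskine--Szpiro~\cite[Lemme~I.1.8]{ps}. It follows that $\cH^0(C)$ locally has projective dimension at most $m$. By the Auslander--Buchsbaum formula, its associated points have codimension at most $m$. They also lie in the given closed subset.
\end{proof}

\subsection{Generic baby Verma modules}

Let $U$ be the unipotent radical of $B$, with Lie algebra $\fu$. For $\alpha\in\Phi$, let $h_\alpha\in\ft$ be the differential of $\alpha^\vee$, and choose root vectors with $[e_\alpha,e_{-\alpha}]=h_\alpha$. We have $h_\alpha\neq0$, because the derived subgroup of $G$ is simply connected. We use the same symbol for a weight and its differential. Since $w\rho-\rho\in\Z\Phi$, the dot action of $W$ makes sense on $\ft^*$.

Let $Y_0$ be the variety of pairs $(\xi,\nu)\in\fg^*\times\ft^*$ such that
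\[
\xi(\fu)=0\qquad\text{and}\qquad\nu(x)^\ell-\nu(x^{[\ell]})=\xi(x)^\ell\quad\text{for all }x\in\ft.
\]
It is a finite \'etale cover of $\fu^\perp\subset\fg^*$. For $(\xi,\nu)\in Y_0$, consider the baby Verma module
\[
\sV(\xi,\nu)=\cU_\xi(\fg)\otimes_{\cU_\xi(\fb)}\bk_{\nu+2\rho},
\]
where $\cU_\xi$ denotes the reduced enveloping algebra. By the PBW theorem, these modules are the fibers of a free $\cO(Y_0)$-module of finite rank with an $\cO(Y_0)$-linear action of $\fg$. Our normalization is such that for $\lambda\in\bX$ we have
\begin{equation}
\label{eqn:coind}
\sV(0,\lambda)\cong\Ind_{B_1}^{G_1}(\lambda);
\end{equation}
see~\cite[II.3.5]{jantzen}. For $g\in G$ and a $\fg$-module $E$, let ${}^gE$ be the same space with $x\in\fg$ acting as $\Ad(g^{-1})x$. We fix representatives in $G$ of the elements of $W$.

Call $\xi$ \emph{generic} if it vanishes on all root spaces and $\xi(h_\alpha)\neq0$ for all $\alpha\in\Phi$. The following computation is classical.

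\begin{lem}
\label{lem:generic}
Let $(\xi,\nu)\in Y_0$ with $\xi$ generic, and let $w\in W$. Then $\coH_0(\fu,{}^w\sV(\xi,\nu))$ is one-dimensional, and $\ft$ acts on it by $w\bullet\nu$.
\end{lem}

\begin{proof}
Let $\fb'$ be the Lie algebra of a Borel subgroup containing $T$, and let $\rho'$ be half the sum of the roots not in $\fb'$. Let $\sV_{\fb'}$ be the $\cU_\xi(\fg)$-module induced from the character $\nu+\rho+\rho'$ of $\fb'$, with canonical generator $v$. Thus $\sV_\fb=\sV(\xi,\nu)$.

Suppose that $\fb''$ is obtained from $\fb'$ by replacing one of its simple roots, $-\beta$, by $\beta$. The vector $e_\beta^{\ell-1}v$ is killed by the root vectors of $\fb''$, and has weight $\nu+\rho+\rho'-\beta=\nu+\rho+\rho''$. Since $\xi(h_\beta)\neq0$ we have $\nu(h_\beta)\notin\mathbb{F}_\ell$, so $e_{-\beta}^{\ell-1}e_\beta^{\ell-1}v$ is a nonzero multiple of $v$. We obtain a surjection $\sV_{\fb''}\to\sV_{\fb'}$ between modules of the same dimension. Hence all the modules $\sV_{\fb'}$ are isomorphic.

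Now take $\fb'$ opposite to $\Ad(w^{-1})\fb$. Then $\sV_{\fb'}$ is free over the restricted enveloping algebra of $\Ad(w^{-1})\fu$, on one generator of weight $\nu+\rho-w^{-1}\rho$. Twisting by $w$ gives the result.
\end{proof}

\subsection{A vanishing result}

\begin{prop}
\label{prop:support}
Let $\lambda\in\bX$ and $g\in G$. Suppose that $\lambda$ is a weight of $\ft$ on $\coH_\bullet(\fu,{}^g\sV(0,\lambda))$. Then $g\in\overline{BwB}$ for some $w\in W_\lambda$.
\end{prop}

\begin{proof}
Let $m=\dim\fu$, and let $Y=G\times Y_0$, a smooth affine variety. The complexes $\sC(\fu,{}^g\sV(\xi,\nu))$, for $(g,\xi,\nu)\in Y$, are the fibers of a complex $C$ of free $\cO(Y)$-modules in degrees $-m,\dots,0$. The Lie algebra $\ft$ acts on $C$ by $\cO(Y)$-linear chain maps.

\emph{Step 1: $C$ is a resolution.} Let $\Sigma\subset Y$ be the closed subset where $\xi$ vanishes on $\Ad(g^{-1})\fu$. At a point outside $\Sigma$, some central element $x^\ell-x^{[\ell]}$ of $\cU(\fu)$ acts invertibly on ${}^g\sV(\xi,\nu)$. It acts by zero on $\bk$, so the fiber of $C$ is acyclic.

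Let $\Sigma_w$ be the part of $\Sigma$ where $g\in BwB$, and let $|w|$ be the length of $w$. The cell $BwB$ has codimension $m-|w|$ in $G$. For $g$ in this cell, $(\fu+\Ad(g^{-1})\fu)^\perp$ has codimension $|w|$ in $\fu^\perp$. So $\Sigma_w$ is an \'etale cover of a vector bundle over $BwB$, and has pure codimension $m$ in $Y$. By Lemma~\ref{lem:acyclicity}, $C$ is a resolution of $A:=\coH^0(C)$, and the associated primes of $A$ have codimension $m$.

\emph{Step 2: a dense subset of $\Sigma_w$.} Let $B\times B$ act on $Y$ by
\[
(b_1,b_2)\cdot(g,\xi,\nu)=(b_1gb_2^{-1},b_2\xi,\nu).
\]
The fibers of $A$ at two points in the same orbit are isomorphic as modules over $\ft=\fb/\fu$. Let $\Sigma_w^\circ\subset\Sigma_w$ be the union of the orbits of the points $(w,\xi,\nu)$ with $\xi$ generic. We claim that $\Sigma_w^\circ$ is dense in $\Sigma_w$.

If $\xi$ is generic, the group $U\cap w^{-1}Uw$ acts on the affine space $\xi+(\fb+\Ad(w^{-1})\fb)^\perp$. Both have dimension $m-|w|$. The differential of the orbit map at $\xi$ is injective, because $\xi([e_\alpha,e_{-\alpha}])\neq0$ for all $\alpha$. So this orbit is dense. As $\xi$ runs over the generic elements, these affine spaces cover a dense open subset of $(\fu+\Ad(w^{-1})\fu)^\perp$. This proves the claim.

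\emph{Step 3: the support of $A$.} Using the action of $\ft$, regard $A$ as a module over $\cO(Y\times\ft^*)$. Let $Z$ be an irreducible component of its support. Since $A$ is finitely generated over $\cO(Y)$, the projection $Z\to Y$ is finite. The ideal of $Z$ is the annihilator of an element of $A$, so its intersection with $\cO(Y)$ is an associated prime of $A$. By Step~1, the image of $Z$ has codimension $m$. It is therefore the closure of a component of some $\Sigma_w$.

By Step~2, the points $(g,\xi,\nu,\nu')$ of $Z$ lying over $\Sigma_w^\circ$ are dense in $Z$. At such a point, $\nu'$ is a weight of the fiber of $A$ at $(g,\xi,\nu)$, by Nakayama's lemma. Lemma~\ref{lem:generic} then gives $\nu'=w\bullet\nu$. We have proved that
\begin{equation}
\label{eqn:support}
\operatorname{supp}(A)\subset\bigcup_{w\in W}\{(g,\xi,\nu,\nu')\mid g\in\overline{BwB},\ \nu'=w\bullet\nu\}.
\end{equation}

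\emph{Step 4: conclusion.} Let $y=(g,0,\lambda)$. By Step~1, we have an isomorphism of $\ft$-modules $\coH_\bullet(\fu,{}^g\sV(0,\lambda))\cong\Tor_\bullet^{\cO(Y)}(A,\bk_y)$. This module is killed by the ideal of $y$ and by the annihilator of $A$ in $\cO(Y\times\ft^*)$. Our assumption thus implies that $(y,\lambda)\in\operatorname{supp}(A)$. The result follows from~\eqref{eqn:support} and Lemma~\ref{lem:weights}\eqref{it:stab}.
\end{proof}

\part{The equivalence}
\label{pt:equiv}

\textbf{Overview.} In Section~\ref{sec:proof} we show that the counit $\Xi_\lambda\Omega_\lambda\to\mathrm{id}$ is invertible, and deduce Theorem~\ref{thm:main}. In Section~\ref{sec:range} we determine the blocks to which this theorem applies.

\section{Proof of the main theorem}
\label{sec:proof}

\subsection{A complex on the partial flag variety}

Let $\cV$ be the direct image under $\Fr:G/P\to\dot G/\dot P$ of the vector bundle associated with $\St_\lambda$. It is a $G$-equivariant vector bundle, on which $G_1$ acts linearly over the structure sheaf. Let $o\in\dot G/\dot P$ be the base point. As a $G_1T$-module, the fiber of $\cV$ at $o$ is
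\begin{equation}
\label{eqn:fiber}
\cV_o\cong\Ind_{P_1T}^{G_1T}(\St_\lambda)\cong\Ind_{B_1T}^{G_1T}(\lambda+\ell\varsigma_I),
\end{equation}
where we use~\cite[II.3.18]{jantzen}. By~\eqref{eqn:coind}, the fiber at $\Fr(g)o$ is isomorphic to ${}^g\sV(0,\lambda)$ as a $\fg$-module. Set
\[
\cK=(\St_\lambda^*\otimes\sC(\fn,\cV))_{M_1}.
\]
Since $\St_\lambda$ is alone in its block of $M_1$, the complex $\St_\lambda\otimes\cK$ is a direct summand of $\sC(\fn,\cV)$. In particular, $\cK$ is a $T$-equivariant complex of vector bundles in degrees $-d,\dots,0$. Evaluation at the base point of $G/P$ gives a surjection $\cV_o\to\St_\lambda$. It induces a surjection $\mathrm{ev}:\cH^0(\cK)\to\bk_o$ onto the skyscraper sheaf at $o$.

\begin{prop}
\label{prop:K}
The complex $\cK$ has cohomology only in degree $0$, and $\mathrm{ev}$ is an isomorphism.
\end{prop}

\begin{proof}
Let $g\in G$, let $E={}^g\sV(0,\lambda)$, and let $K$ be the fiber of $\cK$ at $\Fr(g)o$. Then $\St_\lambda\otimes K$ is a direct summand of the complex of $M_1$-modules $\sC(\fn,E)$. Let $\fm$ be the Lie algebra of $M$. Since $\fu=(\fu\cap\fm)\ltimes\fn$, the complex $\sC(\fu,E)$ is the total complex of $\sC(\fu\cap\fm,\sC(\fn,E))$. So the $\ft$-module $\coH_\bullet(\fu,E)$ has the direct summand
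\[
\coH_0(\fu\cap\fm,\St_\lambda)\otimes\coH^\bullet(K)=\bk_\lambda\otimes\coH^\bullet(K).
\]
If $K$ is not acyclic, Proposition~\ref{prop:support} shows that $g\in\overline{BwB}$ for some $w\in W_\lambda=W_I$, so that $g\in P$. Thus the fibers of $\cK$ are acyclic away from $o$. This point has codimension $d$. By Lemma~\ref{lem:acyclicity}, $\cK$ is a resolution of a sheaf $\cH$ of finite length supported at $o$.

We compute its length using $T$-characters. Set $D=\prod_{\alpha\in\Phi^+\smallsetminus\Phi_I^+}(1-e^{-\ell\alpha})$. Filtering $\cH$ by skyscraper sheaves and using the Koszul resolution of $\bk_o$, we find that the Euler characteristic of the fiber $\cK_o$ is $D\cdot\ch(\cH)$. On the other hand, \eqref{eqn:fiber} gives
\[
\ch(\cV_o)=\ch(\St_\lambda)\cdot\prod_{\alpha\in\Phi^+\smallsetminus\Phi_I^+}\frac{1-e^{-\ell\alpha}}{1-e^{-\alpha}}.
\]
So $\sC(\fn,\cV_o)$ has Euler characteristic $D\cdot\ch(\St_\lambda)$. Characters determine classes in the Grothendieck group of $M_1T$-modules, and all the exponents in $D$ lie in $\ell\bX$. Applying the exact functor $(\St_\lambda^*\otimes-)_{M_1}$, we see that $\cK_o$ has Euler characteristic $D$. Hence $\ch(\cH)=1$, and the surjection $\mathrm{ev}$ is an isomorphism.
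\end{proof}

\subsection{Full faithfulness}

\begin{prop}
\label{prop:ff}
The functor $\Omega_\lambda$ is fully faithful on $\Dfg_{\dot P}(\bL)$.
\end{prop}

\begin{proof}
Using truncation, it is enough to show that the counit $\epsilon_V:\Xi_\lambda\Omega_\lambda(V)\to V$ is invertible for all $V\in\Rep(\dot P)$. By Lemma~\ref{lem:Omega-V} and the projection formula,
\[
\Omega_\lambda(V)\cong R\Gamma(\dot G/\dot P,\cV\otimes\cL(V)).
\]

Suppose first that $V$ is injective. Then $V$ is a summand of a direct sum of copies of $\cO(\dot P)$. The sheaf $\cL(\cO(\dot P))$ is the direct image of $\cO_{\dot G}$ under the flat affine map $\dot G\to\dot G/\dot P$, and $\dot G$ is affine. So $\cF\otimes\cL(V)$ has no higher cohomology for any quasi-coherent sheaf $\cF$, and the functor $\cF\mapsto\Gamma(\cF\otimes\cL(V))$ is exact. In particular $\Omega_\lambda(V)$ is concentrated in degree $0$. By Lemma~\ref{lem:adjoint},
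\[
\coH^i(\Xi_\lambda\Omega_\lambda(V))\cong\Gamma(\dot G/\dot P,\cH^i(\cK)\otimes\cL(V)).
\]
By Proposition~\ref{prop:K}, this vanishes for $i\neq0$.

Since $\Xi_\lambda$ is right t-exact and $\Omega_\lambda$ is left t-exact, they induce an adjoint pair on the hearts, with counit $\coH^0(\epsilon_V)$. The right adjoint in this pair is $\Ind_P^G(\St_\lambda\otimes\Fr^*(-))$. By uniqueness of adjoints, $\coH^0(\epsilon_V)$ is identified with the evaluation map
\[
\bigl(\St_\lambda^*\otimes\Ind_P^G(\St_\lambda\otimes\Fr^*(V))\bigr)_{P_1}\to V .
\]
This is the map $\Gamma(\mathrm{ev}\otimes\cL(V))$, which is invertible by Proposition~\ref{prop:K}.

For arbitrary modules we use dimension shifting. Consider the assertion that, for all $V$, the map $\coH^j(\epsilon_V)$ is bijective for $j<n$ and injective for $j=n$. It holds for $n<-d$, since then all the groups involved vanish. Embed $V$ in an injective module, and apply the four lemma to the resulting long exact sequences. The assertion for $n$ gives first the surjectivity of $\coH^n(\epsilon_V)$ for all $V$, and then the injectivity of $\coH^{n+1}(\epsilon_V)$. So it holds for all $n$.
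\end{proof}

\subsection{The essential image}
\label{ss:image}

For $\mu\in\bXpp_I$, set
\[
V_\mu=\Ind_{\dot B}^{\dot P}(\mu-\varsigma_I),\qquad\cE(\mu)=\cL_{\tcN_I}(V_\mu).
\]
By~\cite[II.3.19]{jantzen} we have $\St_\lambda\otimes\Fr^*(V_\mu)\cong\Ind_B^P(\lambda+\ell\mu)$. Lemma~\ref{lem:Omega-V} and Kempf's vanishing theorem then give
\begin{equation}
\label{eqn:generators}
\Omega_\lambda\varkappa_I(\cE(\mu))\cong\Omega_\lambda(V_\mu)\cong R\Ind_B^G(\lambda+\ell\mu).
\end{equation}
Let $r_\mu$ be the length of the element of $W$ that takes $\lambda+\ell\mu$ to $\eta(\mu)$. We recall Andersen's strong linkage principle~\cite[II.6.13--6.16]{jantzen}, in which $\uparrow$ is the linkage order:
\begin{itemize}
\item[$(*)$] The module $\irr(\eta(\mu))$ occurs exactly once as a composition factor of the cohomology of~\eqref{eqn:generators}, in degree $r_\mu$. Every other composition factor $\irr(\eta)$ satisfies $\eta\uparrow\eta(\mu)$.
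\end{itemize}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The modules $V_\mu$ generate $\Dfg_{\dot P}(\bL)$ as a triangulated category. By $(*)$, their images lie in $\Db\Rep_\lambda(G)$. By $(*)$ again, Lemma~\ref{lem:weights}\eqref{it:bij} and induction on $\uparrow$, these images generate a subcategory containing every simple object of $\Rep_\lambda(G)$. In view of Proposition~\ref{prop:ff}, $\Omega_\lambda$ is an equivalence onto $\Db\Rep_\lambda(G)$. The claims about $F_\lambda$ follow from~\eqref{eqn:Omega-linear} and \S\ref{ss:koszul}.
\end{proof}

\begin{rmk}
\label{rmk:failure}
We have $\Omega_\lambda=R\Ind_P^G\circ\psi_\lambda$, where $\psi_\lambda$ is defined by inducing only from $H$ to $P$. For $\lambda=-\varsigma_I$ this is the factorization in~\eqref{eqn:players}. Lemma~\ref{lem:adjoint} applies equally to $\psi_\lambda$.

Let $G=\mathrm{GL}_{2\ell}$ and $M=\mathrm{GL}_\ell\times\mathrm{GL}_\ell$. Take $\lambda=-\varsigma_I$, which is $I$-adapted. Then $\fn$ is abelian, and $\bigwedge^d\fn$ is a character divisible by $\ell$. The left adjoint of $\psi_\lambda$ therefore sends $\psi_\lambda(\bk)=\St_\lambda$ to an object whose cohomology in degree $-d$ is $(\St_\lambda^*\otimes\bigwedge^d\fn\otimes\St_\lambda)_{M_1}\neq0$. So $\psi_\lambda$ is not fully faithful. Since $\Omega_\lambda$ is, $R\Ind_P^G$ is not fully faithful on the image of $\psi_\lambda$. Thus the formality theorem and the induction theorem are both false in this example.
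\end{rmk}

\section{The range of the main theorem}
\label{sec:range}

In this section we prove Theorem~\ref{thm:range}. The implication $\eqref{it:r1}\Rightarrow\eqref{it:r2}$ is Theorem~\ref{thm:main}.

\subsection{Existence of adapted weights}
\label{ss:existence}

Assume~\eqref{it:r3}. We may suppose that $\lambda$ lies in the closure of the fundamental alcove. Set $m_0=1$ and $\alpha_0^\vee=-\sum_{i\geq1}m_i\alpha_i^\vee$. Let $a_i=\la\lambda+\rho,\alpha_i^\vee\ra$ for $i\geq1$, and $a_0=\ell+\la\lambda+\rho,\alpha_0^\vee\ra$. These integers are nonnegative, and $\sum_{i\geq0}m_ia_i=\ell$. The coroots $\alpha_i^\vee$ with $a_i=0$ form a basis of $\Phi_\lambda^\vee$.

Since $\Z\Phi^\vee\cong\Z^{r+1}/\Z(m_0,\dots,m_r)$, the torsion subgroup of $\Z\Phi^\vee/\Z\Phi_\lambda^\vee$ has order $c=\gcd\{m_i\mid a_i\neq0\}$. This number divides $\ell$. If $c=\ell$, then exactly one $a_i$ is nonzero, and $a_i=1$, $m_i=\ell$. This is excluded by~\eqref{it:r3}. So $c=1$, and $\Phi_\lambda^\vee$ is the intersection of $\Phi^\vee$ with a linear subspace. Hence $\Phi_\lambda$ is $W$-conjugate to some $\Phi_I$.

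For any such $I$, we can replace $\lambda$ by a dot-conjugate under $W$ to achieve $\Phi_\lambda=\Phi_I$. Adding an integral combination of the weights $\ell\varsigma_{\{s\}}$ with $s\in I$, we obtain an $I$-adapted weight. This proves~\eqref{it:r1}.

\subsection{An obstruction in the Grothendieck group}

Now suppose that~\eqref{it:r3} fails, for a pair $(\lambda',i)$. Then $\Phi^\vee_{\lambda'}$ contains all the $\alpha_j^\vee$ with $0\leq j\leq r$, except $\alpha_i^\vee$. So for every $\eta\in\Waff\bullet\lambda$, the subsystem $\Phi_\eta$ is proper and has rank $r$.

The Grothendieck group of $\Rep_\lambda(G)$ carries the Euler form
\[
(E,E')=\sum_k(-1)^k\dim\Ext^k_G(E,E').
\]
The Weyl characters $\chi(\eta)$, for $\eta\in\bX^+\cap\Waff\bullet\lambda$, form an orthonormal basis~\cite[II.4.13]{jantzen}. For such $\eta$ and for $\gamma\in\bX$, set
\[
f_\eta(\gamma)=\Bigl(\chi(\eta)\cdot\sum_{\gamma'\in W\gamma}e^{\ell\gamma'},\ \chi(\eta)\Bigr).
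\]

\begin{lem}
\label{lem:finite}
In a given coset of $\Z\Phi$, only finitely many weights $\eta\in\bX^+\cap\Waff\bullet\lambda$ can have the same function $f_\eta$.
\end{lem}

\begin{proof}
Fix a $W$-invariant Euclidean norm, and let $x=\eta+\rho$. The product in the definition of $f_\eta(\gamma)$ equals $\sum_{\gamma'}\chi(\eta+\ell\gamma')$. So $f_\eta(\gamma)$ is the sum of the signs of the elements $w\in W$ such that $wx-x\in\ell W\gamma$. By Lemma~\ref{lem:weights}\eqref{it:stab}, the elements that contribute for some $\gamma$ are those of $W_\eta$.

Since $x$ is strictly dominant, $|wx-x|$ attains its maximum $R$ over $W_\eta$ at exactly one element, the longest one. Hence $R=\max\{\ell|\gamma|\mid f_\eta(\gamma)\neq0\}$, and $R$ is determined by $f_\eta$. For $\alpha\in\Phi_\eta$ we have $|\la x,\alpha^\vee\ra|\cdot|\alpha|=|s_\alpha x-x|\leq R$. As $\Phi_\eta$ has rank $r$, this leaves finitely many possibilities in each coset of $\Z\Phi$.
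\end{proof}

Suppose, for a contradiction, that $F$ is a functor as in~\eqref{it:r2}. Let $\theta$ be the sum of the roots in $\Phi^+\smallsetminus\Phi_J^+$, a dominant character of $\dot P_J$. For $n\geq0$, let $E_n$ be the image under $F$ of the line bundle $\cO_{\tcN_J}(n\theta)$. Ignoring gradings, we have
\[
\Ext^\bullet_G(E_n,E_{n'})\cong\coH^\bullet\bigl(\dot B,\Sym(\dot\fn_J^*)\otimes\bk_{(n'-n)\theta}\bigr).
\]
The weights of $\dot\fn_J^*$ are positive roots. By~\cite[II.4.10]{jantzen}, this space is therefore $\bk$ if $n=n'$, and it vanishes if $n<n'$ and $\theta\neq0$. In particular $E_n$ is indecomposable, and its class is $\pm\chi(\eta_n)$ for a dominant weight $\eta_n$.

Assume first that $J\neq S$, so that $\theta\neq0$. Then the weights $\eta_n$ are pairwise distinct. Let $V=\Ind_{\dot P_J}^{\dot G}(n\theta)$. The evaluation map $\cO_{\tcN_J}\otimes V\to\cO_{\tcN_J}(n\theta)$ gives a nonzero morphism $E_0\otimes\Fr^*(V)\to E_n$. The scheme-theoretic center of $G$ acts trivially on $\Fr^*(V)$, and by a single character on each $E_n$. Hence $\eta_n\in\eta_0+\Z\Phi$. Finally, tensoring with a line bundle is an autoequivalence which commutes with the action of $\Repf(\dot G)$. So for any $V'\in\Repf(\dot G)$, the integer $(E_n\otimes\Fr^*(V'),E_n)$ is independent of $n$. The functions $f_{\eta_n}$ are therefore all equal, contradicting Lemma~\ref{lem:finite}.

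If $J=S$, the objects $E_0\otimes\Fr^*(V)$ generate $\Db\Rep_\lambda(G)$. Each $\chi(\eta)$ in our basis is then the product of $\chi(\eta_0)$ with an element of $\Z[\ell\bX]$. Comparing highest weights, we see that all dominant weights in $\Waff\bullet\lambda$ are congruent modulo $\ell\bX$. Each coset $w\bullet\lambda+\ell\bX$ contains dominant weights, so $W_\lambda=W$ by Lemma~\ref{lem:weights}\eqref{it:stab}. This contradicts $\Phi_\lambda\neq\Phi$, and completes the proof of Theorem~\ref{thm:range}.\qed

\part{Applications}
\label{pt:appl}

\textbf{Overview.} Section~\ref{sec:fm} identifies the images of exotic sheaves under $F_\lambda$ and proves Theorem~\ref{thm:fm}. Section~\ref{sec:cohomology}, which is independent of it, proves Theorems~\ref{thm:cohomology} and~\ref{thm:vanishing}.

\section{The graded Finkelberg--Mirkovi\'c conjecture}
\label{sec:fm}

\subsection{Images of exotic sheaves}

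Let $\ell$, $\lambda$ and $I$ be as in Theorem~\ref{thm:fm}. Then $\lambda$ is $I$-adapted. For $\mu\in\bX$ we have $w_\mu=v_\mu t_\mu$, where $v_\mu\in W$ is the shortest element that makes $\mu$ dominant~\cite[\S10.1]{ar}. If $\mu\in\bXpp_I$, a positive coroot is negative on $\lambda+\ell\mu+\rho$ exactly when it is negative on $\mu$. Hence $\eta(\mu)=w_\mu\bullet\lambda$, and $r_\mu$ is the length of $v_\mu$.

We recall the definition of exotic sheaves from~\cite[\S\S9.4--9.5]{ar}; it is valid in very good characteristic by~\cite[\S2.2]{acr}. It uses a total order $\leq'$ on $\bX$, of which we need only the following property:
\begin{equation}
\label{eqn:order}
\text{if $\mu,\nu\in\bXpp_I$ and $w_{\nu'}\leq w_\mu$ for some $\nu'\in W_I\nu$, then $\nu\leq'\mu$.}
\end{equation}
Here $\leq$ is the Bruhat order. Let $\cD_{<\mu}$ be the triangulated category generated by the objects $\cE(\nu)\la n\ra$ with $\nu<'\mu$, and set $n_I=|\Phi_I^+|$. The objects $\Delta_I(\mu)$ and $\nabla_I(\mu)$ are characterized by two conditions. First, there are morphisms
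\[
\Delta_I(\mu)\to\cE(\mu)\la-r_\mu-n_I\ra[-n_I]\to\nabla_I(\mu)
\]
whose cones lie in $\cD_{<\mu}$. Second, $\Hom(\Delta_I(\mu),\cD_{<\mu})=\Hom(\cD_{<\mu},\nabla_I(\mu))=0$.

\begin{lem}
\label{lem:order}
Let $\mu,\nu\in\bXpp_I$. If $\eta(\nu)\uparrow\eta(\mu)$, then $\nu\leq'\mu$.
\end{lem}

\begin{proof}
Let $A_0$ be the fundamental alcove. Choose a sequence of affine reflections taking $\eta(\mu)$ to $\eta(\nu)$ and strictly lowering the weight at each step. Let $x$ be their product. Applying the same reflections to $w_\mu\bullet A_0$, we see that $xw_\mu\bullet A_0\uparrow w_\mu\bullet A_0$. The first of these alcoves is dominant, since its closure contains $\eta(\nu)$. So $xw_\mu=w_{\nu'}$ for some $\nu'\in\bX$. The stabilizer of $\lambda$ in $\Waff$ is $W_I$, so $\nu'\in W_I\nu$. By a theorem of Ye and Wang, recalled in~\cite[\S10.1]{ar}, the order $\uparrow$ on dominant alcoves agrees with the Bruhat order. Hence $w_{\nu'}\leq w_\mu$, and we conclude by~\eqref{eqn:order}.
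\end{proof}

\begin{prop}
\label{prop:exotic}
For $\mu\in\bXpp_I$, we have
\[
F_\lambda(\Delta_I(\mu))\cong\weyl(w_\mu\bullet\lambda),\qquad F_\lambda(\nabla_I(\mu))\cong\coweyl(w_\mu\bullet\lambda).
\]
\end{prop}

\begin{proof}
Let $\cC\subset\Db\Rep_\lambda(G)$ be the triangulated subcategory generated by the modules $\irr(\eta(\nu))$ with $\nu<'\mu$. By Lemma~\ref{lem:order} and $(*)$, it is generated by $F_\lambda(\cD_{<\mu})$. By the same lemma and strong linkage for Weyl modules, it is also generated by the modules $\weyl(\eta(\nu))$ with $\nu<'\mu$. So $F_\lambda(\nabla_I(\mu))$ and $\coweyl(\eta(\mu))$ both lie in the right orthogonal of $\cC$.

In the Verdier quotient by $\cC$, we have isomorphisms
\[
F_\lambda(\nabla_I(\mu))\cong R\Ind_B^G(\lambda+\ell\mu)[r_\mu]\cong\irr(\eta(\mu))\cong\coweyl(\eta(\mu)),
\]
by~\eqref{eqn:generators} and $(*)$. The quotient functor is fully faithful on the right orthogonal of $\cC$, so the second claim follows. The first is proved in the same way, using the left orthogonal.
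\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fm}]
We use the following results of~\cite[Section~5 and Appendix~A]{acr}, valid for very good $\ell$. The category $\Perv^\mix_{\Wh,I}(\Gr,\bk)$ is a graded highest weight category. There is an equivalence $\mathbf{P}_I$ from its bounded derived category to $\Db\Coh^{\dot G\times\Gm}(\tcN_I)$ which takes the Tate twist $\la1\ra$ to $\la1\ra[1]$. It takes the standard and costandard objects labeled by $\mu$ to $\Delta_I(\mu)$ and $\nabla_I(\mu)$.

Set $\bQ_\lambda=F_\lambda\circ\mathbf{P}_I$. We now argue as in~\cite[\S11.5]{ar}. The formula for $\Ext$-groups follows from Theorem~\ref{thm:main}. The images of the standard and costandard objects are given by Proposition~\ref{prop:exotic}. These objects generate the two halves of the t-structure, so $\bQ_\lambda$ is t-exact. On both sides, a simple object is the image of a nonzero map from a standard object to a costandard one. As $\bQ_\lambda$ is exact and faithful, it preserves simple objects. Finally, it sends the indecomposable tilting object labeled by $\mu$ to a tilting module having $\tilt(w_\mu\bullet\lambda)$ as a summand. The endomorphism ring of this module is a finite-dimensional $\Z$-graded algebra with local degree-zero part, so it is local. Hence the module is indecomposable.
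\end{proof}

\subsection{A counterexample in characteristic \texorpdfstring{$2$}{2}}
\label{ss:counterexample}

The category $\Perv_{\Wh,I}(\Gr,\bk)$ of ordinary Whittaker perverse sheaves is defined for every $\ell$, so the singular Finkelberg--Mirkovi\'c conjecture mentioned in~\cite[\S1.3]{ar2} can be formulated for every $\ell$. We show that it is false in this generality.

Let $G=\mathrm{GSp}_4$ and $\ell=2$. We record weights by their restrictions to $\mathrm{Sp}_4$, so that $\rho=(2,1)$, $\alpha_s=(0,2)$ and $\alpha_t=(1,-1)$. Choose $\lambda\in\Waff\bullet0$ with $\lambda+\rho=(1,0)$. This weight satisfies the inequalities of Theorem~\ref{thm:fm}, with $I=\{s\}$, and Theorem~\ref{thm:main} applies to it.

\begin{prop}
There is no equivalence $\Perv_{\Wh,I}(\Gr,\bk)\cong\Rep_\lambda(G)$ which takes the costandard object labeled by $\mu$ to $\coweyl(w_\mu\bullet\lambda)$ for all $\mu$.
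\end{prop}

\begin{proof}
The $W$-conjugate labels $\mu=(2,1)$ and $\mu'=(-1,2)$ correspond to the highest weights $(3,1)$ and $(2,0)$. The weight $(2,0)$ has multiplicity $2$ in $\coweyl(3,1)$, and the only larger dominant weights of this module are $(3,1)$ and $(2,2)$. In characteristic $2$, the weights of $\irr(1,1)$ are the four weights $(\pm1,\pm1)$. By Steinberg's tensor product theorem, $(2,0)$ is then a weight of neither $\irr(3,1)$ nor $\irr(2,2)$. Hence $[\coweyl(3,1):\irr(2,0)]=2$.

The strata labeled by $\mu$ and $\mu'$ lie in one spherical orbit, which is an affine bundle over the flag variety of $\mathrm{SO}_5$. So the corresponding multiplicity can be computed on that flag variety. The Whittaker category there has four costandard objects $\nabla_y$, indexed by the minimal representatives $y=e,t,ts,tst$ of $W_I\backslash W$. The Schubert varieties of these four elements are smooth. (The last one is the preimage of a plane in the variety $\mathbb{P}^3$ of isotropic planes.)

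We use the averaging functor from ordinary to Whittaker sheaves~\cite[Section~3]{ar2}. It is exact, and sends the costandard objects labeled by $y$ and $sy$ to $\nabla_y$. It sends the intersection cohomology complex labeled by $y$ to the simple object labeled by $y$. By smoothness, the class of this complex is the alternating sum of the costandard classes over the Bruhat interval below $y$. The simple Whittaker objects therefore have classes
\[
[\nabla_e],\qquad[\nabla_t]-[\nabla_e],\qquad[\nabla_{ts}]-[\nabla_t],\qquad[\nabla_{tst}]-[\nabla_{ts}].
\]
So every $\nabla_y$ is multiplicity-free, in contradiction with the first paragraph.
\end{proof}

\section{Cohomology of the Frobenius kernel}
\label{sec:cohomology}

In this section we assume that $\ell$ is good.

\subsection{Cotangent bundles of partial flag varieties}

The proof of Theorem~\ref{thm:vanishing} uses the familiar observation that an injective Frobenius action on a finite-dimensional graded space forces it to lie in degree $0$; compare~\cite{hr}. We apply it on a transversal slice, both to functions and to top forms.

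\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
We omit the Frobenius twists, and set $X=G\times^{P_I}\fn_I$ and $d=\dim\fn_I$. This variety depends only on $\Phi$ and $I$. So we may assume that $G$ is a product of general linear groups and of simply connected quasi-simple groups not of type $A$. Then the following facts hold~\cite[Sections~2 and~5]{jantzen2}:
\begin{itemize}
\item $\fg$ has a nondegenerate invariant symmetric bilinear form $(\,,)$;
\item there are finitely many nilpotent orbits, and their orbit maps are separable;
\item each nilpotent $e\in\fg$ admits a cocharacter $\tau$ with $\Ad(\tau(z))e=z^2e$.
\end{itemize}
In particular $X\cong T^*(G/P_I)$. So $X$ has a $G$-invariant volume form, which has degree $d$ for dilation of the fibers. Moreover $X$ is Frobenius split, by~\cite{klt}; see also~\cite[Theorem~5.1.3]{bk}.

Let $f:X\to\fg$ be the natural proper map, and suppose that $R^if_*\cO_X\neq0$ for some $i>0$. The support of this sheaf is a union of nilpotent orbits. Choose an orbit $\mathbb{O}=G\cdot e$ which is open in the support, and a cocharacter $\tau$ for $e$. Let $z\in\Gm$ act on $\fg$ and $X$ by $\tau(z)^{-1}$ followed by dilation by $z^2$. This action fixes $e$. Choose a $\Gm$-stable complement $\fs$ to $T_e\mathbb{O}=[\fg,e]$ in $\fg$. Set $\cS=e+\fs$ and $X'=X\times_\fg\cS$, with projection $f':X'\to\cS$.

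\emph{Step 1: passage to the slice.} Choose a smooth locally closed subvariety $Q\subset G$ through $1$ whose tangent space at $1$ is complementary to the centralizer $\fg_e$. The action map $Q\times\cS\to\fg$ is \'etale at $(1,e)$, and the pullback of $X$ along it is $Q\times X'$. This has three consequences over a neighborhood of $e$ in $\cS$.

First, $X'$ is smooth of dimension $n=2d-\dim\mathbb{O}$. Its normal bundle in $X$ is trivial, with fiber $\fg/\fs\cong T_e\mathbb{O}$.

Second, $X'$ is Frobenius split. Indeed, a splitting of $X$ pulls back along \'etale maps, so we have one on $Q\times X'$ over a neighborhood of $(1,e)$. To split $X'$, pull a function back to $Q\times X'$, apply this splitting, and restrict to $\{1\}\times X'$.

Third, by flat base change, the support of $R^if'_*\cO_{X'}$ is $\cS\cap\mathbb{O}$, in which $e$ is an isolated point. So the stalk $A$ of this sheaf at $e$ is a nonzero finite-dimensional $\Gm$-module. Since $i>0$, this forces $n>0$.

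\emph{Step 2: the weight of the volume form.} The nondegenerate form $([x,e],[y,e])\mapsto(e,[x,y])$ on $T_e\mathbb{O}$ is multiplied by $z^2$ under our action. So $\Gm$ acts on $\det T_e\mathbb{O}$ with weight $\dim\mathbb{O}$. The bundle $\det TX$ is equivariantly the trivial line bundle twisted by the weight $2d$. Hence, over a neighborhood of $e$, the bundle $\det TX'$ is the trivial line bundle twisted by the weight $n$. Let $A'$ be the stalk of $R^if'_*\omega_{X'}$ at $e$. It follows that $A'$ is isomorphic to $A$, with all weights shifted by a nonzero integer.

\emph{Step 3: Frobenius and its trace.} The Frobenius map $\cO_{X'}\to\Fr_*\cO_{X'}$ and its dual, the trace map $\Fr_*\omega_{X'}\to\omega_{X'}$, are canonical. (In this step $\Fr$ is the absolute Frobenius.) They induce semilinear endomorphisms of $A$ and of $A'$ which commute with the action of $\Gm(\bk)$. The first multiplies weights by $\ell$. The second divides weights by $\ell$, and kills the weight spaces whose weight is prime to $\ell$.

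Because $X'$ is split over a neighborhood of $e$, the first endomorphism is injective and the second is surjective. As $A$ and $A'$ are finite-dimensional, both must be concentrated in weight $0$. This contradicts Step~2.

Hence $R^if_*\cO_X=0$ for all $i>0$. Since $\fg$ is affine, the theorem follows.
\end{proof}

\subsection{Restriction to the Frobenius kernel}

\begin{lem}
\label{lem:G1}
Let $\lambda$ be $I$-adapted, and let $V\in\Repf(\dot P_I)$. Set $\cE=\cL_{\tcN_I}(V)$ and $E=F_\lambda(\cE)$. There is a $\dot G$-equivariant algebra isomorphism
\[
\Ext^\bullet_{G_1}(E,E)\cong\coH^\bullet(\tcN_I,\mathcal{E}nd(\cE))=\bigoplus_{i,j}R^i\Ind_{\dot P_I}^{\dot G}\bigl(\End(V)\otimes\Sym^j(\dot\fn_I^*)\bigr),
\]
under which the summand indexed by $(i,j)$ has degree $i+2j$.
\end{lem}

\begin{proof}
The functor $\Ind_{G_1}^G$ is exact, and sends $E$ to $E\otimes\Fr^*(\cO(\dot G))$. Hence
\[
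\Ext^n_{G_1}(E,E)\cong\varinjlim_A\Ext^n_G(E,E\otimes\Fr^*(A)),
\]
where $A$ runs over the finite-dimensional subspaces of $\cO(\dot G)$ stable under both regular actions. One of these actions is used to form the $\Ext$-groups, and the other gives the action of $\dot G$ on the limit. By Theorem~\ref{thm:main}, the limit is
\[
\varinjlim_A\bigoplus_m\Hom(\cE,\cE\otimes A\la m\ra[m+n])\cong\bigoplus_{i+2j=n}\coH^i\bigl(\dot P_I,\End(V)\otimes\Sym^j(\dot\fn_I^*)\otimes\cO(\dot G)\bigr).
\]
This is the required space, since $\coH^i(\dot P_I,-\otimes\cO(\dot G))\cong R^i\Ind_{\dot P_I}^{\dot G}$. On both sides, the product is composition of morphisms followed by multiplication in $\cO(\dot G)$. The isomorphisms~\eqref{eqn:linear} are natural and compatible with tensor products, so the two products agree.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cohomology}]
By \S\ref{ss:existence}, a subset $I$ as in the statement exists, and $\Waff\bullet0$ contains an $I$-adapted weight $\lambda$. Let $\mu\in\bXpp_I$ be such that $\eta(\mu)=0$, and set $\cE=\cE(\mu)$. The weight $0$ is minimal among dominant weights. So~\eqref{eqn:generators} and $(*)$ show that $F_\lambda(\cE)\cong\bk[-r_\mu]$. By Lemma~\ref{lem:G1},
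\begin{equation}
\label{eqn:HG1}
\coH^\bullet(G_1,\bk)\cong\coH^\bullet(\tcN_I,\mathcal{E}nd(\cE)).
\end{equation}

We claim that $\cE$ is a line bundle. By~\eqref{eqn:HG1}, the algebra $\coH^0(\tcN_I,\mathcal{E}nd(\cE))$ embeds in the even part of $\coH^\bullet(G_1,\bk)$, so it is commutative. The map $\tcN_I\to\dot\fg$ is proper, and it is generically finite onto its image by Richardson's dense orbit theorem. So some principal open subset of $\dot\fg$ has a nonempty affine preimage in $\tcN_I$. The endomorphism algebra of $\cE$ over this preimage is a localization of $\coH^0(\tcN_I,\mathcal{E}nd(\cE))$, hence is commutative. This proves the claim.

Thus $\mathcal{E}nd(\cE)=\cO_{\tcN_I}$, and the first two assertions follow from~\eqref{eqn:HG1} and Theorem~\ref{thm:vanishing}.

Finally, let $G=\mathrm{GL}_n$, and write $n=a\ell+b$ with $0\leq b<\ell$. The Levi factor of $P_I$ has $b$ blocks of size $a+1$ and $\ell-b$ blocks of size $a$. So $\tcN_I$ maps properly and birationally onto the closure of the nilpotent orbit of Jordan type $(\ell^a,b)$, which is $\{x\in\dot\fg\mid x^\ell=0\}$. This variety is normal~\cite{donkin,mvdk}, so its ring of functions is $\cO(\tcN_I)$.
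\end{proof}

\end{document}
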